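# Hilbert's fifth problem for symmetric spaces, Bol loops and Moufang loops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Moufang loop, and more generally every Bol loop, with continuous multiplication on a topological manifold is real-analytic. We deduce this from the corresponding theorem for symmetric spaces in the sense of Loos. No differentiability, invariant metric, invariant uniformity or invariant measure is assumed. Following Kinyon, we work with a self-distributive operation in place of the multiplication. The main step is a Borsuk–Ulam argument showing that the power maps of a topological symmetric space are open at the base point. This forces the automorphism group to be locally compact.

## 1. Introduction

Gleason [5] and Montgomery and Zippin [14] solved Hilbert's fifth problem by showing that a topological group on a manifold is a Lie group. Lie theory extends to Moufang loops [13, 11, 9], to Bol loops [16] and to symmetric spaces [12], but in each case it starts from a differentiability assumption. Hilbert's fifth problem for these structures asks whether continuity is enough. We show that it is.

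### 1.1. Results

A *manifold* is a second countable Hausdorff space locally homeomorphic to $\mathbb R^n$, for a fixed $n$. It need not be connected. The case $n=0$ is trivial, so we take $n\ge1$. *Analytic* means real-analytic.

A *topological symmetric space* is a manifold $M$ with a continuous operation $(x,y)\mapsto x\circ y=s_x(y)$ such that:

- **(S1)** $x\circ x=x$;
- **(S2)** $x\circ(x\circ y)=y$;
- **(S3)** $x\circ(y\circ z)=(x\circ y)\circ(x\circ z)$;
- **(S4)** $x$ is an isolated fixed point of $s_x$.

These are the axioms of Loos [12], with smoothness replaced by continuity. Let $\operatorname{Aut}(M)$ be the group of homeomorphisms preserving $\circ$, with the compact-open topology.

**Theorem A.** *Every topological symmetric space $M$ has a unique analytic structure, compatible with its topology, for which $\circ$ is analytic. Continuous homomorphisms between such spaces are analytic. If $M$ is connected, then $\operatorname{Aut}(M)$ is a Lie group acting transitively and analytically on $M$.*

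A *loop* is a set $Q$ with a multiplication and an identity element $1$, such that all translations $L_x:y\mapsto xy$ and $R_y:x\mapsto xy$ are bijective. Its divisions are $x\backslash z=L_x^{-1}z$ and $z/y=R_y^{-1}z$. It is a (left) *Bol loop* if
$$x(y(xz))=(x(yx))z .$$
Moufang loops are the loops satisfying this identity and its mirror image. Bruck loops and gyrogroups are also Bol loops.

**Theorem B.** *Let $Q$ be a Bol loop on a manifold, with continuous multiplication. Then $Q$ has a unique analytic structure, compatible with its topology, for which multiplication and both divisions are analytic. Continuous homomorphisms between such loops are analytic. In particular, this holds for Moufang loops.*

Kuz'min [11] and Kerdman [9] showed that simply connected analytic Moufang loops correspond, up to isomorphism, to finite-dimensional real Mal'cev algebras. Theorem B therefore gives a purely topological classification.

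**Corollary C.** *Isomorphism classes of topological Moufang loops on connected, simply connected $n$-manifolds correspond bijectively to isomorphism classes of $n$-dimensional real Mal'cev algebras.*

Neither (S4) nor the Bol identity can be omitted.

- The operation $x\circ y=y$ satisfies (S1)–(S3) on every manifold, including non-smoothable ones.
- The loop $x*y=x+y+\max(x,0)\max(y,0)$ on $\mathbb R$ is associative on negative triples, but $(1*1)*(-1)\ne1*(1*(-1))$. By the identity theorem, it is not analytic in any analytic structure.

### 1.2. Previous results

Beyond the case of groups, the strongest earlier results known to me assume equicontinuity or differentiability.

- Hudson [7, 8] obtained Lie structures for loops carrying an invariant uniformity. This hypothesis builds in equicontinuity of the group generated by the translations.
- Loos [12] proved that a connected *smooth* symmetric space is homogeneous under a Lie group of automorphisms.
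- For a connected *differentiable* Bol loop, the left translations topologically generate a Lie group. See Nagy and Strambach [15, 16], who also relate such loops to symmetric spaces.

Theorems A and B remove these hypotheses in all dimensions. To my knowledge both theorems are new, and Theorem B is new already for Moufang loops.

The classical theory of transformation groups does not apply directly, because the group generated by the $s_x$, or by the $L_x$, is not known in advance to lie in a locally compact group. Proving this is our main task. A proof of the Hilbert–Smith conjecture, which concerns groups already known to be locally compact, has recently been announced [18]. It could be used to shorten Section 3, but we do not use it.

### 1.3. Method

The guiding idea comes from Kinyon [10]. He observed that the Lie theory of a group is carried by conjugation rather than by multiplication. The relevant property is (S3), which says that all left translations are automorphisms. He assumes that such a *rack* is smooth and pointed, and differentiates it to obtain a Leibniz algebra.

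We apply the same principle, to unpointed racks, in order to produce the smooth structure. The translations of a loop do not preserve its multiplication. The translations of its associated rack, the *core* introduced by Bruck [2] for Moufang loops, preserve the rack operation and everything defined from it.

We define from $\circ$ alone a family of sets $U[m]$ and prove that they form a neighbourhood basis at a point. This makes bounded families of automorphisms equicontinuous. The sets combine the escape neighbourhoods of Gleason's method [5] with high powers. The high powers take care of possible small $p$-adic subgroups, which we therefore never have to exclude directly.

### 1.4. Conventions and quoted results

For a manifold $M$, the group $\operatorname{Homeo}(M)$ with the compact-open topology is a second countable metrizable topological group acting continuously on $M$ [1].

A *chart at $o$* is an open subset of $M$ identified with $\mathbb R^n$ so that $o=0$. A *ball* is an open Euclidean ball centred at $0$, and $B(r)$ is the ball of radius $r$. We put $S^{-1}=\varnothing$.

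We use standard degree theory, sheaf cohomology, Pontryagin duality and Lie group theory, together with the following results.

**(BU) Borsuk, Borsuk–Ulam** [3, §4]. An odd continuous map $S^{n-1}\to\mathbb R^n\setminus\{0\}$ is not homotopic to a constant. If $\Omega\subset\mathbb R^{n+1}$ is a bounded open neighbourhood of $0$ with $\Omega=-\Omega$, and $f:\partial\Omega\to\mathbb R^n$ is continuous, then $f(v)=f(-v)$ for some $v\in\partial\Omega$.

**(MZ) Montgomery–Zippin** [14, §6.3]; see also [6]. A second countable locally compact group $G$ acting continuously, faithfully and transitively on a connected manifold $M$ is a Lie group. The orbit map $G/G_o\to M$ is a homeomorphism.

**(L) Loos** [12, Ch. II]. Let $r\in\{\infty,\omega\}$, and let $M$ be a $C^r$ symmetric space, meaning that $M$ and $\circ$ are of class $C^r$. The canonical connection of $M$ is complete. Its exponential map $\operatorname{Exp}_o:T_oM\to M$ is a local $C^r$ diffeomorphism at $0$, and
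$$\operatorname{Exp}_o(tv)\circ\operatorname{Exp}_o(t'v)=\operatorname{Exp}_o((2t-t')v).$$

## 2. Small compact groups

We need a local form of Newman's theorem [17, 4], and its analogue for circles and solenoids. The averaging argument is classical. We include a proof of the exact statement used.

**Lemma 2.1.** *Let $\mathbb R^n\subset M$ be a chart in a manifold. Let $A\subset\operatorname{Homeo}(M)$ be a compact subgroup which either*

1. *has prime order, or*
2. *is abelian, with dual group isomorphic to a nonzero subgroup of $\mathbb Q$.*

*Suppose that $gy\in\mathbb R^n$ and $|gy-y|\le1$ whenever $g\in A$ and $|y|\le5$. Then $A$ fixes every point of $B(1)$.*

**Proof.** The set $V=\{y\in M:Ay\subset B(5)\}$ is open and invariant, and $B(4)\subset V\subset B(5)$. Using normalized Haar measure, put
$$a(y)=\int_A gy\,dg\qquad(y\in V).$$
The map $a:V\to\mathbb R^n$ is continuous and constant on orbits, and $|a(y)-y|\le1$.

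Suppose that $w\in B(1)$ is not fixed by $A$. During the straight-line homotopy from $a$ to the inclusion, all preimages of $w$ stay in $B(2)$. So $K=a^{-1}(w)$ is compact, and $a$ has degree $1$ over $w$.

A fixed point $y\in V$ satisfies $a(y)=y$. Hence $K$ lies in the invariant open set $V'=V\setminus\operatorname{Fix}(A)$, and $a|_{V'}$ also has degree $1$ over $w$. Write $a|_{V'}=\bar a\pi$, where $\pi:V'\to Y=V'/A$ is the orbit map. The space $Y$ is locally compact Hausdorff and $\pi$ is proper.

*Case 1: $A$ has prime order $p$.* Each $g\in A$ is injective on $B(5)$ and has degree $1$ over $0$, again by a straight-line homotopy. So it preserves orientation. The action on $V'$ is free, and therefore $\pi$ is a $p$-sheeted covering of oriented manifolds. The degree of $a|_{V'}$ over $w$ is then divisible by $p$, a contradiction.

*Case 2.* We use sheaf cohomology with rational coefficients. Pull back the generator of $H^n_{\{w\}}(\mathbb R^n)$ by $\bar a$. Since $K/A$ is compact, this gives a class in $H^n_c(Y)$. Its image in $H^n_c(V')$ evaluates to $1$ on the fundamental class. So it suffices to prove that $H^n_c(Y)=0$.

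Let $y_0\in V'$. Its stabilizer is a proper closed subgroup of $A$, so some nontrivial character $\chi$ of $A$ is trivial on it. Extend $gy_0\mapsto\chi(g)$ to a continuous function $F_0:V'\to\mathbb C$, and put
$$F(y)=\int_A\chi(g)^{-1}F_0(gy)\,dg .$$
Then $F(gy)=\chi(g)F(y)$ and $F(y_0)=1$.

Let $W\subset Y$ be any open set such that $F$ has no zero on $\pi^{-1}W$. Let $\theta\in H^1(\pi^{-1}W)$ be the pullback by $F$ of a generator of $H^1(\mathbb C\setminus\{0\})$.

Each fibre of $\pi$ over $W$ is a compact group $A/A_y$ whose dual is torsion-free of rank one and contains $\chi$. It is thus an inverse limit of circles under covering maps, and its rational cohomology has as a basis the restrictions of $1$ and $\theta$. By proper base change, these two classes define a quasi-isomorphism $\mathbb Q_W\oplus\mathbb Q_W[-1]\to R\pi_*\mathbb Q$ over $W$. Consequently
$$H_c^{j+1}(\pi^{-1}W)\cong H_c^{j+1}(W)\oplus H_c^j(W).$$
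Since $\pi^{-1}W$ is an $n$-manifold, $H^j_c(W)=0$ for all $j\ge n$.

Call an open subset of $Y$ *good* if $H^j_c$ vanishes on all its open subsets for all $j\ge n$. We have shown that good sets cover $Y$. By the Mayer–Vietoris sequence for compact supports, finite unions of good sets are good. Compactly supported cohomology commutes with directed unions of open sets, so $H^n_c(Y)=0$. ∎

## 3. The local structure of a topological symmetric space

In this section $M$ is a topological symmetric space, $o\in M$, and a chart at $o$ is fixed. By (S2) and (S3), each $s_x$ is an involutive automorphism, and
$$s_{x\circ y}=s_xs_ys_x. \tag{1}$$
The map $x\mapsto s_x$ is continuous into $\operatorname{Homeo}(M)$.

### 3.1. Powers

For $x,y\in M$, define $P_k=P_k(x,y)$, $k\in\mathbb Z$, by
$$P_0=x,\qquad P_1=y,\qquad P_{k+1}=P_k\circ P_{k-1}. \tag{2}$$
By (S2), the recurrence is equivalent to $P_{k-1}=P_k\circ P_{k+1}$. So it determines the sequence in both directions and is invariant under reversal.

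Each $P_k$ is continuous, commutes with automorphisms, and satisfies $P_k(x,x)=x$. By (1), we have $s_{P_{k+1}}s_{P_k}=s_{P_k}s_{P_{k-1}}$ for all $k$. Telescoping gives
$$s_{P_k(x,y)}\,s_x=(s_ys_x)^k\qquad(k\in\mathbb Z). \tag{3}$$

We write $y^k=P_k(o,y)$. In particular, $y^2=y\circ o$.

### 3.2. Fixed points are uniformly isolated

Axiom (S4) gives no uniformity in $x$. The next lemma, an elementary argument in the style of Smith theory, supplies it.

**Lemma 3.1.** *There is a ball $B_0$ such that $x,y\in B_0$ and $x\circ y=y$ imply $x=y$.*

**Proof.** Since $o\circ o=o$, we can choose balls $B_0\subset\dots\subset B_{n+1}$ with $B_j\circ B_j\subset B_{j+1}$, starting from the largest. Suppose that $x,y\in B_0$ are distinct and that $s=s_x$ fixes $y$.

Let $D^j$ be the closed unit disc in $\mathbb R^j$. For $0\le j\le n+1$, we construct continuous maps $h_j:D^j\to B_j$ with
$$h_j(0)=x,\qquad h_j|_{\partial D^j}=y,\qquad h_j(-v)=s\,h_j(v).$$
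For $j=0$ the disc is a point with empty boundary, and we put $h_0(0)=x$.

Given $h_j$, define a map on the boundary of the upper half of $D^{j+1}$, using $h_j$ on the flat part $D^j$ and the constant $y$ on the hemisphere. Since $B_j$ is convex, this extends to a map of the upper half-disc into $B_j$. Extend it to the lower half by $h_{j+1}(-v)=s\,h_{j+1}(v)$. The definitions agree on $D^j$, and the image lies in $B_{j+1}$.

Put $h=h_{n+1}$. By (S4), there is an open neighbourhood $O$ of $x$ whose closure contains no other fixed point of $s$. Replacing $O$ by $O\cap sO$, we may assume that $sO=O$.

The set $\Omega=h^{-1}(O)$ misses $\partial D^{n+1}$. So it is a bounded symmetric open neighbourhood of $0$ in $\mathbb R^{n+1}$. By (BU), some $v\in\partial\Omega$ satisfies $h(v)=h(-v)=s\,h(v)$. Then $h(v)$ is a fixed point of $s$ in $\overline O\setminus O$, a contradiction. ∎

**Lemma 3.2.** *There is a compact neighbourhood $U\subset B(1)$ of $o$ with the following properties.*

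1. *If $x,y\in U$ and $x\circ y=y$, then $x=y$.*
2. *For $x\in U$, the compact set $T_x=\{s_zs_x:z\in U\}$ contains no nontrivial finite subgroup and no nontrivial divisible abelian subgroup of $\operatorname{Homeo}(M)$.*

**Proof.** Choose $U\subset B_0\cap B(1)$ so small that, for $z,x\in U$, the map $s_zs_x$ sends $\overline{B(5)}$ into the chart and moves its points by at most $1$. This is possible because $s_os_o=\mathrm{id}$. Property 1 holds by Lemma 3.1.

Suppose that property 2 fails. We claim that $T_x$ contains a group $A$ of one of the two types in Lemma 2.1. For a nontrivial finite subgroup this is clear.

The closure of a nontrivial divisible abelian subgroup of $T_x$ is a compact divisible abelian group contained in $T_x$. Its dual is nonzero and torsion-free, so it maps onto a nonzero subgroup of $\mathbb Q$. Dualizing gives a closed subgroup $A$ of the second type.

By Lemma 2.1, $A$ fixes $x$. If $s_zs_x\in A$ with $z\in U$, then $z\circ x=x$, so $z=x$. Thus $A$ is trivial, a contradiction. ∎

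We fix such a neighbourhood $U$.

### 3.3. Existence of small roots

**Proposition 3.3.** *For every $q\ge1$, the map $y\mapsto y^q$ sends each neighbourhood of $o$ onto a neighbourhood of $o$.*

**Proof.** For a ball $B$, put
$$C(B)=\{(x,y)\in B\times B:x\ne y\}.$$
This space is homotopy equivalent to $S^{n-1}$. More precisely, if $S\subset B$ is a sphere centred at $0$, then $y\mapsto(0,y)$ is a homotopy equivalence $S\to C(B)$.

Choose $B$ so small that $P_j(B\times B)\subset U$ for $0\le j\le q$. Using the chart, define
$$E(x,y)=P_q(x,y)-x\in\mathbb R^n\qquad(x,y\in B).$$

*Step 1: $E$ has no zero on $C(B)$.* Suppose that $P_q(x,y)=x$, and put $\tau=s_ys_x$. By (3), $\tau^q=\mathrm{id}$, and the finite group generated by $\tau$ lies in $T_x$. By Lemma 3.2(2), $\tau=\mathrm{id}$. Hence $y\circ x=\tau x=x$, and so $y=x$.

*Step 2: $E$ is odd for an involution.* Define $R:M\times M\to M\times M$ by
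$$R(x,y)=\big(P_q(x,y),P_{q-1}(x,y)\big).$$
Since (2) is invariant under reversal, $P_j(R(x,y))=P_{q-j}(x,y)$ for all $j$. Thus $R$ is an involution. It fixes the diagonal pointwise, so it preserves the complement of the diagonal. Moreover,
$$E(R(x,y))=-E(x,y) \tag{4}$$
whenever both $(x,y)$ and $R(x,y)$ lie in $B\times B$.

*Step 3: $E$ is not null-homotopic.* Choose balls $B_0\subset\dots\subset B_n=B$ with $R(C(B_j))\subset C(B_{j+1})$. For $0\le j\le n$, we construct continuous maps
$$h_j:S^{j-1}\to C(B_j),\qquad h_j(-v)=R\,h_j(v).$$
Start with the empty map $h_0$. If $j\le n-1$, then $h_j$ extends to a map of the upper hemisphere of $S^j$ into $C(B_j)$, because $C(B_j)\simeq S^{n-1}$ and $j-1<n-1$. For $j=0$, this just means choosing a point. Extending to the lower hemisphere by equivariance gives $h_{j+1}$.

By (4), the composite $Eh_n:S^{n-1}\to\mathbb R^n\setminus\{0\}$ is odd. By (BU), it is not null-homotopic. Hence $E:C(B)\to\mathbb R^n\setminus\{0\}$ is not null-homotopic.

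*Step 4: conclusion.* Let $D\subset B$ be any closed disc of positive radius centred at $0$. Since $E(0,y)=y^q$, Step 3 shows that $y\mapsto y^q$ is not null-homotopic as a map $\partial D\to\mathbb R^n\setminus\{0\}$.

Let $|w|<\min_{y\in\partial D}|y^q|$. Then $y\mapsto y^q-w$ is homotopic to this map, so it cannot extend over $D$ without a zero. Therefore $w=y^q$ for some $y\in D$. ∎

### 3.4. A neighbourhood basis defined by the operation

For a neighbourhood $W$ of $o$ and an integer $m\ge1$, put
$$W[m]=\big\{\,x^{m!}\ :\ x\in M,\ \ x^j\in W\text{ for all integers } |j|\le m\cdot m!\,\big\}.$$

**Proposition 3.4.**

1. *Each $W[m]$ is a neighbourhood of $o$.*
2. *Every open neighbourhood $O$ of $o$ contains $U[m]$ for all sufficiently large $m$.*
3. *If $g\in\operatorname{Aut}(M)$, $go=o$ and $gW\subset U$, then $g(W[m])\subset U[m]$.*

**Proof.** The finitely many conditions on $x$ define a neighbourhood of $o$, so (1) follows from Proposition 3.3. Statement (3) follows from $g(x^j)=(gx)^j$.

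Suppose that (2) fails. Then for infinitely many $m$ there is a point $x_m$ with
$$x_m^j\in U\quad(|j|\le m\cdot m!),\qquad x_m^{m!}\notin O .$$
Let $r\in\mathbb Q$. For all large $m$, the number $r\cdot m!$ is an integer of absolute value at most $m\cdot m!$. By compactness of $U$ and a diagonal argument, we may pass to a subsequence along which
$$z(r)=\lim_m x_m^{\,r\cdot m!}\in U$$
exists for every $r\in\mathbb Q$. By equation (3) of §3.1,
$$s_{z(r)}s_o=\lim_m\,(s_{x_m}s_o)^{r\cdot m!}.$$
Thus $r\mapsto s_{z(r)}s_o$ is a group homomorphism from $\mathbb Q$ to $\operatorname{Homeo}(M)$, with image in $T_o$. It is trivial by Lemma 3.2(2). Hence $z(1)\circ o=o$, and so $z(1)=o$. But $z(1)$ is a limit of points outside the open set $O$, a contradiction. ∎

## 4. The automorphism group

In this section $M$ is a connected topological symmetric space. The results of Section 3 apply at every point of $M$.

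**Lemma 4.1.**

1. *The group generated by the maps $s_x$ is transitive on $M$.*
2. *Every nonempty open subset $W$ generates $M$ under $\circ$.*

**Proof.** By Proposition 3.3 with $q=2$, the set $\{z\circ o:z\in M\}$ is a neighbourhood of $o$, for every $o$. So all orbits of the group are open. This proves the first assertion.

For the second, put $W_0=W$ and $W_{k+1}=W_k\circ W_k$. These sets are open because each $s_x$ is a homeomorphism, and they increase by (S1). Their union $N$ is the subset generated by $W$, and it is open.

*We first show that $N$ is dense.* The closure $\overline N$ is closed under $\circ$. So for $z\in\overline N$, the involution $s_z$ preserves $\overline N$, and hence also its interior $N'$.

Suppose that $N'$ has a boundary point $o$. Take a chart at $o$ and $U$ as in Lemma 3.2. Choose balls $B_0\subset\dots\subset B_{n+1}\subset U$ with $B_j\circ B_j\subset B_{j+1}$.

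Pick $x\in N'\cap B_0$. Follow the segment from $x$ to $o$ as far as its first point $y$ outside $N'$. This gives a path $\gamma:I=[0,1]\to\overline N\cap B_0$ with $\gamma(0)=x$ and $\gamma(1)=y\notin N'$.

For $0\le j\le n+1$, we construct continuous maps $H_j:S^{j-1}\times I\to N'\cap B_j$ with
$$H_j(v,0)=x,\qquad H_j(-v,t)=\gamma(t)\circ H_j(v,t).$$
Start with the empty map $H_0$. Given $H_j$, let $S^j_+$ be the closed upper hemisphere. The map $H_j$ and the constant $x$ define a map on
$$(S^{j-1}\times I)\cup(S^j_+\times\{0\}).$$
This set is a retract of $S^j_+\times I$, so the map extends to $S^j_+\times I$ with values in $N'\cap B_j$. Extend it to the lower hemisphere by the required equivariance. The new values lie in $N'\cap B_{j+1}$, since $\gamma(t)\in\overline N\cap B_0$. At $t=0$ they equal $x\circ x=x$. This defines $H_{j+1}$.

Apply (BU) to $H_{n+1}(\cdot,1):S^n\to\mathbb R^n$. We obtain a point $z=H_{n+1}(v,1)=H_{n+1}(-v,1)$ of $N'\cap U$ with $y\circ z=z$. Lemma 3.2(1) gives $z=y$, contradicting $y\notin N'$.

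So the nonempty open set $N'$ has no boundary. Hence $N'=M$, and $N$ is dense.

*Now let $o\in M$ be arbitrary.* The set $\{z:z\circ o\in N\}$ is open. It is nonempty by Proposition 3.3 and the density of $N$. It therefore contains some $z\in N$, and then $o=z\circ(z\circ o)\in N$. ∎

**Theorem 4.2.** *The group $\operatorname{Aut}(M)$ is locally compact.*

**Proof.** Fix a metric inducing the topology of $M$. Fix $o$ and $U$ as in Section 3, and a compact neighbourhood $W$ of $o$ contained in the interior of $U$. Put
$$\mathcal F=\{g\in\operatorname{Aut}(M):\ go=o,\ \ gW\subset U,\ \ g^{-1}W\subset U\}.$$
This is a neighbourhood of the identity in the stabilizer of $o$. We show that it is compact.

*Pointwise boundedness.* By Lemma 4.1(2), each $y\in M$ is the value of a $\circ$-word at finitely many points of $W$. For $g\in\mathcal F$, the point $gy$ is the value of the same word at points of $U$. Hence $\mathcal Fy$ lies in a compact set.

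*Equicontinuity at $o$.* Given an open neighbourhood $O$ of $o$, choose $m$ with $U[m]\subset O$. By Proposition 3.4, every $g\in\mathcal F$ maps the neighbourhood $W[m]$ into $O$.

*Equicontinuity at any point $y$.* By Lemma 4.1(1), $y=bo$ for some $b=s_{a_1}\cdots s_{a_k}$. For $g\in\mathcal F$ and $u\in M$,
$$g(bu)=ga_1\circ\big(ga_2\circ\cdots(ga_k\circ gu)\cdots\big).$$
The points $ga_i$ stay in a compact set. As $u\to o$, we have $gu\to o$ uniformly in $g$. Uniform continuity on compact sets shows that the distance from $g(bu)$ to $gy$ tends to $0$, uniformly in $g\in\mathcal F$. Since $b$ is a homeomorphism, this is equicontinuity at $y$.

Note that $\mathcal F=\mathcal F^{-1}$. By the Arzelà–Ascoli theorem, every sequence $(g_i)$ in $\mathcal F$ has a subsequence along which both $g_i$ and $g_i^{-1}$ converge uniformly on compact sets. The limits are mutually inverse, preserve $\circ$, fix $o$ and map $W$ into $U$. So $\mathcal F$ is compact.

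Finally, consider the compact set
$$\mathcal K=\{s_zs_og:\ z\in U,\ g\in\mathcal F\}.$$
Let $g_i\to\mathrm{id}$ in $\operatorname{Aut}(M)$. By Proposition 3.3, for large $i$ we can write $g_io=z_i\circ o$ with $z_i\to o$. The automorphisms $(s_{z_i}s_o)^{-1}g_i$ fix $o$ and tend to the identity, so they eventually lie in $\mathcal F$. Thus $g_i\in\mathcal K$ for large $i$. Since $\operatorname{Aut}(M)$ is metrizable, $\mathcal K$ is a neighbourhood of the identity. ∎

## 5. Proof of Theorem A

The following automatic smoothness statement is standard. We give the short proof.

**Lemma 5.1.** *Let $r\in\{\infty,\omega\}$. A continuous homomorphism $\varphi$ between $C^r$ symmetric spaces is of class $C^r$.*

**Proof.** Use exponential coordinates at a point $o$ and at $\varphi(o)$, and let $\psi$ represent $\varphi$ in these coordinates. By (L), in both charts $u\circ0=2u$ and $0\circ v=-v$ near $0$. Hence
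$$u\circ v=2u-v+O(|u|^2+|v|^2).$$
Also $\psi(2v)=\psi(v\circ0)=2\psi(v)$ for small $v$. So $\psi(v)=2^k\psi(2^{-k}v)$ for all $k\ge0$ and all $v$ in a fixed small ball.

For small $u,v$ it follows that
$$\psi\big(2^k\,[(2^{-k}u)\circ(2^{-k}v)]\big)=2^k\,\big[(2^{-k}\psi(u))\circ(2^{-k}\psi(v))\big].$$
Letting $k\to\infty$ gives $\psi(2u-v)=2\psi(u)-\psi(v)$. Taking $u=(a+b)/2$ and $v=b$ yields $\psi(a+b)=\psi(a)+\psi(b)$ for small $a,b$. A continuous, locally additive map is linear near $0$. ∎

**Proof of Theorem A.** First let $M$ be connected. By Lemma 4.1, Theorem 4.2 and (MZ), the group $G=\operatorname{Aut}(M)$ is a transitive Lie group. Give $M$ the analytic structure of $G/G_o$. We have
$$(go)\circ y=g\,s_o\,g^{-1}y .$$
Since $s_o\in G$ and $G\to G/G_o$ has local analytic sections, $\circ$ is analytic.

In general, each component $X$ of $M$ is closed under $\circ$, since $X\circ X$ is connected and contains $X$. Give each component the analytic structure just constructed.

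Let $X,Y$ be components, and fix $x_0\in X$. The map $s_{x_0}$ takes $Y$ isomorphically onto a component, so it is analytic on $Y$ by Lemma 5.1. For $x\in X$, the automorphism $s_{x_0}s_x$ is isotopic to the identity, so it preserves $Y$. We obtain a continuous map
$$\rho:X\to\operatorname{Aut}(Y),\qquad\rho(x)=s_{x_0}s_x|_Y .$$
By (1), $\rho(x\circ x')=\rho(x)\rho(x')^{-1}\rho(x)$. Every Lie group is an analytic symmetric space under $g\circ h=gh^{-1}g$, so $\rho$ is analytic by Lemma 5.1. Therefore $x\circ y=s_{x_0}(\rho(x)y)$ is analytic on $X\times Y$.

Lemma 5.1 gives the assertion about homomorphisms. Applied to the identity map, it gives uniqueness. ∎

## 6. Proof of Theorem B

Let $Q$ be a Bol loop on an $n$-manifold, with continuous multiplication. The maps
$$(x,y)\mapsto(x,xy),\qquad(x,y)\mapsto(xy,y) \tag{5}$$
are continuous bijections of $Q\times Q$. By invariance of domain they are homeomorphisms. So both divisions are continuous.

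### Step 1. The core is a topological symmetric space

The Bol identity says that
$$L_xL_yL_x=L_{x(yx)}. \tag{6}$$
Put $x^{-1}=1/x$. Taking $y=x^{-1}$ in (6) gives $L_{x^{-1}}=L_x^{-1}$.

Define the *core* operation by $x\circ y=x(y^{-1}x)$, and write $s_x(y)=x\circ y$ as before. This operation is continuous, and
$$L_{x\circ y}=L_xL_y^{-1}L_x. \tag{7}$$
The operation $gh^{-1}g$ satisfies (S1)–(S3) in any group, and $x\mapsto L_x$ is injective. So the core satisfies (S1)–(S3).

For (S4), suppose that $x\circ y=y$. By (7), the map $g=L_xL_y^{-1}$ satisfies $g^2=\mathrm{id}$. If $y$ is close enough to $x$, then either $g=\mathrm{id}$ or Lemma 2.1 applies to $\{\mathrm{id},g\}$ in a fixed chart. In both cases $g$ has a fixed point $w$. With $u=L_y^{-1}w$ we get $xu=yu$, and so $x=y$.

By Theorem A, each component $X$ of $Q$ has an analytic structure as a symmetric space. We denote this analytic manifold by $X^c$. It remains to show that the loop multiplication is analytic.

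### Step 2. A Lie group of transformations on each component

Let $Q_0$ be the component of $1$. If $X,Y$ are components, then $XY$ lies in a single component $Z$. Since translations are homeomorphisms of $Q$, the maps $L_x:Y\to Z$ and $R_y:X\to Z$ are homeomorphisms for all $x\in X$ and $y\in Y$. In particular, $Q_0Z=Z=ZQ_0$.

Let $\mathcal D$ be the group generated by the maps $L_uL_v^{-1}$, where $u$ and $v$ lie in a common component. These maps are isotopic to the identity, so $\mathcal D$ preserves every component. It contains $L_w$ for all $w\in Q_0$, so it is transitive on every component. It is normalized by each $L_x$, by (6) and the identity
$$L_x(L_uL_v^{-1})L_x^{-1}=(L_xL_uL_x)(L_xL_vL_x)^{-1}.$$

Fix a component $Z$ and a point $z_0\in Z$. Let $\mathcal A$ be the closed subgroup of
$$\operatorname{Aut}(Z^c)\times\operatorname{Homeo}(Q_0)\times\operatorname{Homeo}(Z)$$
consisting of the triples $(\alpha,\beta,\gamma)$ with
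$$\gamma(zy)=\alpha(z)\beta(y)\qquad(z\in Z,\ y\in Q_0). \tag{8}$$
Such a triple is determined by $\alpha$ and $c=\beta(1)$, through the formulas
$$\gamma(z)=\alpha(z)c,\qquad\beta(y)=\alpha(z_0)\backslash\gamma(z_0y).$$
For an arbitrary pair $(\alpha,c)\in\operatorname{Aut}(Z^c)\times Q_0$, these formulas define homeomorphisms $\gamma$ and $\beta$. They depend continuously on $(\alpha,c)$, and $\beta(1)=c$. Equation (8) is then a closed condition on $(\alpha,c)$.

So $\mathcal A$ is homeomorphic to a closed subset of $\operatorname{Aut}(Z^c)\times Q_0$. By Theorem 4.2, it is locally compact. It is also second countable.

For $u,v$ in a common component, (7) gives
$$(L_uL_v^{-1})\,L_z\,(L_u^{-1}L_v)^{-1}=L_{s_us_v(z)} .$$
Hence
$$\big(s_us_v|_Z,\ \ L_u^{-1}L_v|_{Q_0},\ \ L_uL_v^{-1}|_Z\big)\in\mathcal A, \tag{9}$$
and this element depends continuously on $(u,v)$.

Let $G_Z$ be the quotient of $\mathcal A$ by the kernel of $(\alpha,\beta,\gamma)\mapsto\gamma$, with the quotient topology. It acts continuously and faithfully on $Z$. By (9), it contains $\mathcal D|_Z$, so it is transitive. By (MZ), $G_Z$ is a Lie group.

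### Step 3. An analytic structure preserved by left translations

Call an analytic structure on a component $Z$ *admissible* if it is the homogeneous-space structure of a second countable Lie group that acts continuously and faithfully on $Z$ and contains $\mathcal D|_Z$. By Step 2, an admissible structure exists.

It is unique. Indeed, let $G$ and $G'$ be two such groups. The pairs $(g,g')\in G\times G'$ inducing the same homeomorphism of $Z$ form a closed subgroup, hence a second countable Lie group. This group is transitive because $\mathcal D|_Z$ is, and it acts analytically for both structures. So both structures equal its homogeneous-space structure.

Give every component of $Q$ its admissible structure. Each $L_x$ normalizes $\mathcal D$, so it carries admissible structures to admissible structures. By uniqueness, each $L_x$ is an analytic diffeomorphism of $Q$.

### Step 4. Multiplication and divisions are analytic

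Let $X,Y$ be components, let $Z=XY$, and fix $x_0\in X$. The map
$$\rho:X^c\to G_Z,\qquad\rho(x)=L_xL_{x_0}^{-1}|_Z$$
is continuous by (9). By (7), it satisfies $\rho(x\circ x')=\rho(x)\rho(x')^{-1}\rho(x)$. So it is analytic by Lemma 5.1. Since
$$xy=\rho(x)(L_{x_0}y),$$
multiplication $X^c\times Y\to Z$ is analytic.

We claim that $R_y:X^c\to Z$ is an analytic diffeomorphism for each $y\in Y$. It is an analytic bijection between $n$-manifolds. As $x_0$ is arbitrary, it suffices to show that its derivative at $x_0$ is injective.

Let $v$ lie in the kernel of that derivative. Put $c(t)=\operatorname{Exp}_{x_0}(tv)$ and $u(t)=\rho(c(t))$. By (L),
$$u(0)=1,\qquad u(t)u(t')^{-1}u(t)=u(2t-t').$$
Induction gives $u(kt)=u(t)^k$ for all $k\in\mathbb Z$. So $u$ is a homomorphism on $\mathbb Q$, and by continuity it is a one-parameter subgroup of $G_Z$.

We have $u(t)(x_0y)=c(t)y$, and this curve has zero derivative at $t=0$. Thus the vector field generating the flow $u(t)$ vanishes at $x_0y$, and the flow fixes that point. Hence $c(t)y=x_0y$ for all $t$. So $c$ is constant and $v=0$, which proves the claim.

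Taking $Y=Q_0$ and $y=1$ shows that the identity map $X^c\to X$ is an analytic diffeomorphism. The two analytic structures on each component therefore coincide, and multiplication $Q\times Q\to Q$ is analytic.

All left and right translations are analytic diffeomorphisms. So the analytic bijections (5) have invertible derivatives, and their inverses are analytic. Thus both divisions are analytic.

### Step 5. Homomorphisms and uniqueness

If the multiplication and divisions of a Bol loop are analytic, then its core is an analytic symmetric space. A continuous homomorphism of loops is a continuous homomorphism of their cores, so it is analytic by Lemma 5.1. Applying this to the identity map proves uniqueness. This completes the proof of Theorem B. ∎
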